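\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bigO}{\mathcal{O}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}

\title{Random matrices with convex external field and arbitrary external source}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $n\times n$ Hermitian random matrices with density proportional to $\exp(-N\Tr[V(M)-AM])$, where $V$ is real analytic and strongly convex. We prove strong asymptotics in the whole complex plane for the associated multiple orthogonal polynomials of both types, and in particular for the average characteristic polynomial. The asymptotics are uniform over all source matrices $A$ in a norm ball and over all $n=\bigO(N)$. Thus the eigenvalues of $A$ need not be equispaced, the spectrum may have any number of gaps, cusps and outliers, and $N$ may be arbitrarily larger than $n$. The polynomials are described by contour integrals whose amplitudes have complete expansions in $1/N$. We also show that a result of this form forces $V''>0$.
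\end{abstract}

\section{Introduction}

Let $A$ be a fixed $n\times n$ Hermitian matrix and let $N>0$. We give the space of $n\times n$ Hermitian matrices the probability distribution
\begin{equation}\label{prob}
\frac1Z\exp\big(-N\Tr[V(M)-AM]\big)\,dM,
\end{equation}
where $dM$ is Lebesgue measure. The \emph{external field} $V$ is real analytic on $\R$, and we assume that
\begin{equation}\label{hyp}
V''\ge c>0,\qquad \|A\|\le K,\qquad 1\le n\le TN
\end{equation}
for fixed constants $c,K,T$. Nothing else is required of the eigenvalues $a_1,\dots,a_n$ of the \emph{external source} $A$. The usual scaling is $N=n$. We also allow $N/n\to\infty$ at any rate. This is a regime of strong sources, since rescaling $M$ turns it into a model with $N=n$, the same constant $c$, and the source $\sqrt{N/n}\,A$.

\medskip

The model goes back to \cite{BH,ZJ}. For quadratic $V$ its polynomials have exact contour integral representations \cite{BK05}; see \cite{CZ} for a wider class of ensembles with such formulas. For other $V$, asymptotics have been obtained for sources with two distinct eigenvalues \cite{ALT,BDK} and for sources of small rank \cite{BW,BBLP}. Claeys and Wang \cite{CW14} treated the equispaced source $a_j=(j-1)/n$, $N=n$, by means of a vector Riemann--Hilbert problem. Their theorem gives strong asymptotics for one-cut regular fields, and they showed that strongly convex fields are one-cut regular. In \cite{CW22} they deduced local universality for strongly convex $V$. For a general source, the leading order of the free energy follows from \cite{GZ}, and formal expansions are known \cite{EO,EKR}. The lack of rigorous asymptotics for general sources is pointed out in \cite{CW14}, and we know of no later publication which provides them for the polynomials.

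\medskip

We recall the polynomials in question. Let $\Pi(s)=\prod_{j=1}^n(s-a_j)$, and let $\cE$ be the $n$-dimensional kernel of the operator $\Pi(N^{-1}d/dx)$. For distinct $a_j$ it is spanned by the functions $e^{Na_jx}$. The average characteristic polynomial $p(z)=\mathbb E\det(z-M)$ is the multiple orthogonal polynomial of type II \cite{BK04}. That is, it is the unique monic polynomial of degree $n$ with
\begin{equation}\label{orthoII}
\int_\R p(x)Y(x)e^{-NV(x)}dx=0\qquad\text{for all }Y\in\cE .
\end{equation}
Equivalently, the entire function
\begin{equation}
F(s)=\int_\R p(x)e^{N(sx-V(x))}dx
\end{equation}
is divisible by $\Pi$. The multiple orthogonal polynomial of type I is the unique $Q\in\cE$ with
\begin{equation}\label{orthoI}
\int_\R x^kQ(x)e^{-NV(x)}dx=\delta_{k,n-1},\qquad k=0,\dots,n-1 .
\end{equation}
The norming constant for adding a further eigenvalue $a_{n+1}$ is $F(a_{n+1})$. In the setting and notation of \cite{CW14}, $p=p_n^{(n)}$, $Q(x)=q_{n-1}^{(n)}(e^x)/h_{n-1}^{(n)}$ and $F(1)=h_n^{(n)}$. Other degrees are obtained by changing $n$ while $N$ is kept fixed.

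\medskip

The asymptotics are expressed through a pair of functions $J$ and $\sigma$. Let $\alpha_1<\dots<\alpha_m$ be the distinct eigenvalues of $A$, with multiplicities $n_j$. For $b_j\in\R$ and $\kappa_j>0$ put
\begin{equation}
J(\zeta)=\zeta+\sum_{j=1}^m\frac{\kappa_j}{\zeta-b_j},\qquad
\Lambda(\zeta)=\sum_{j=1}^m\frac{\kappa_j}{|\zeta-b_j|^2},\qquad D=\{\zeta:\Lambda(\zeta)>1\}.
\end{equation}
By a lemma of Biane \cite{Biane}, $J$ maps $\C^+\setminus\overline D$ conformally onto the upper half plane $\C^+$, and it extends to a homeomorphism of the closures. By reflection, $J$ maps $\C\setminus\overline D$ conformally onto $\C\setminus\Sigma$, where $\Sigma=J(\partial D)$ is a finite union of real intervals. We write $\omega$ for the inverse map and $\omega_\pm$ for its boundary values from above and below. Define
\begin{equation}\label{sigma}
\sigma(\zeta)=\frac1{2\pi i}\oint\frac{V'(J(\xi))}{\xi-\zeta}\,d\xi .
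\end{equation}
Here the contour is the image under $\omega$ of the boundary of a thin rectangle around $\Sigma$, and $\zeta$ lies inside it. The function $\sigma$ is analytic near $\overline D\cup\R$ and real on $\R$.

\begin{thm}\label{thm:field}
Assume \eqref{hyp}.
\begin{enumerate}[label=(\alph*)]
\item There is exactly one solution $b_j\in\R$, $\kappa_j>0$ of the system
\begin{equation}\label{system}
\sigma(b_j)=\alpha_j,\qquad \kappa_j\sigma'(b_j)=\frac{n_j}N,\qquad j=1,\dots,m .
\end{equation}
\item For this solution, the function $S=\sigma\circ\omega$ equals $V'-g'$, where
\begin{equation}\label{rho}
g(z)=\int_\Sigma\log(z-x)\rho(x)\,dx,\qquad
\rho(x)=\frac1{2\pi^2}\int_\Sigma V''(y)\log\left|\frac{\omega_+(x)-\omega_-(y)}{\omega_+(x)-\omega_+(y)}\right|dy .
\end{equation}
The density $\rho\ge0$ has mass $n/N$, and $e^{Ng}$ is single-valued in $\C\setminus\Sigma$.
\item There are $R,\delta>0$, depending only on $V,K,T$, such that $\Sigma\subset[-R+1,R-1]$ and
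\[
\Re S'\ge \frac c4\quad\text{in }\cR\setminus\Sigma,\qquad\text{where }\cR=\{|\Re z|\le R+2,\ |\Im z|\le\delta\}.
\]
The function $\sigma$ is univalent inside $\omega(\partial\cR)$. Put $\tau=\sigma^{-1}$ and $X=J\circ\tau$. There is a function $W$, analytic inside $S(\partial\cR)$ and real on the real axis, such that $W'=X-\Pi'/(N\Pi)$ and
\begin{equation}\label{W}
\Pi(S(z))\,e^{NW(S(z))}=e^{N(g(z)-V(z)+zS(z))},\qquad z\in\cR\setminus\Sigma .
\end{equation}
\end{enumerate}
\end{thm}

We call $W$ the \emph{dual field}. All these objects depend on $A$ and $N$.

\begin{rmk}
Parametrizations of this kind occur in the physics literature, where one assumes that the spectral curve has genus zero \cite{EO,EKR}, and the fact that $X$ inverts $S$ is a relation of the type used in \cite{ZJ}. Theorem \ref{thm:field} shows that for convex $V$ no such assumption is needed, whatever the number of intervals in $\Sigma$. If the masses $\kappa_j$ are replaced by a constant density on an interval, $J$ becomes the map $\mathbf J$ of \cite{CW14} up to an affine change of variable, and \eqref{rho} becomes the density formula of that paper.
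\end{rmk}

From now on, all estimates are for $N\to\infty$ and are uniform over all $n$ and $A$ satisfying \eqref{hyp}. Constants depend only on $V,K,T$ and on auxiliary parameters such as $\epsilon,\eta,r,l$. The letters $C$ and $c'$ denote positive constants which may change from line to line. Our main result is the following.

\begin{thm}\label{thm:main}
Assume \eqref{hyp}. There is an ellipse $\Gamma\subset\cR$ with foci $\pm R$, depending only on $V,K,T$, such that the interior $\Omega$ of $S(\Gamma)$ contains a fixed neighbourhood of $[-K,K]$, and the following holds.
\begin{enumerate}[label=(\alph*)]
\item In $\Omega$ we have
\begin{equation}\label{asF}
F(s)=\sqrt{\frac{2\pi}N}\,\Pi(s)e^{NW(s)}E(s),\qquad E(s)=\sum_{k=0}^{l-1}\frac{E_k(s)}{N^k}+\bigO(N^{-l})
\end{equation}
for every $l$. The functions $E_k$ are analytic, uniformly bounded, and determined by the recursion \eqref{rec}. The leading term $E_0=\sqrt{\tau'}$ is bounded away from zero.
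\item For every $\epsilon>0$ and $\dist(z,\Sigma)\ge\epsilon$,
\begin{equation}\label{outer}
p(z)=\sqrt{\omega'(z)}\,e^{Ng(z)}\big(1+\bigO(N^{-1})\big).
\end{equation}
\item For every sufficiently small $\eta>0$ and $|\Re z|\le R+\eta$, $|\Im z|\le\eta$,
\begin{equation}\label{inner}
p(z)=\frac{e^{NV(z)}}{i}\sqrt{\frac N{2\pi}}\int_{S(z_-)}^{S(z_+)}\Pi(s)e^{N(W(s)-sz)}E(s)\,ds+\bigO\big(e^{N(\Re g(z)-c')}\big),
\end{equation}
where $z_\pm=\Re z\pm2i\eta$ and the path lies in $\Omega$.
\item There is a function $\hat E$, analytic in $\Omega$, with $\hat E=\sum_{k<l}(-N)^{-k}E_k+\bigO(N^{-l})$ for every $l$, and with the following property. For every $z\in\C$ and every piecewise smooth cycle $\cC$ in $\Omega$ which winds once around each $a_j$,
\begin{equation}\label{asQ}
Q(z)=\sqrt{\frac N{2\pi}}\,\frac1{2\pi i}\oint_\cC\frac{e^{N(sz-W(s))}}{\Pi(s)}\hat E(s)\,ds
+\bigO\left(e^{-c'N}\oint_\cC\left|\frac{e^{N(sz-W(s))}}{\Pi(s)}\right||ds|\right).
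\end{equation}
The error is uniform in $z$ and $\cC$. If $a_j$ is a simple eigenvalue, the coefficient of $e^{Na_jx}$ in $Q$ is
\begin{equation}\label{coef}
\gamma_j=\sqrt{\frac N{2\pi}}\,\frac{e^{-NW(a_j)}}{\Pi'(a_j)}\big(\hat E(a_j)+\bigO(e^{-c'N})\big).
\end{equation}
\end{enumerate}
\end{thm}

Parts (b) and (c) together cover the whole plane, and (a) gives the norming constants. For $V=x^2/2$ one has $\sigma(\zeta)=\zeta$, $W=s^2/2$ and $E=1$, and the integrals are those of \cite{BK05}, with the first one truncated. In general, the theorem reduces any local question about $p$ and $Q$, including at cusps, outliers and merging intervals, to the classical saddle point method. We give two illustrations. The first extends the bulk and edge formulas of \cite{CW14} to all sources.

\begin{cor}\label{cor:regular}
Assume \eqref{hyp} and fix $\epsilon>0$.
\begin{enumerate}[label=(\alph*)]
\item If $\rho(x)\ge\epsilon$, then
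\begin{align*}
p(x)&=2\Re\Big(\sqrt{\omega_+'(x)}\,e^{Ng_+(x)}\Big)+\bigO\big(N^{-1}e^{N\Re g(x)}\big),\\
Q(x)e^{-NV(x)}&=-\frac1\pi\Im\Big(\sqrt{\omega_+'(x)}\,e^{-Ng_+(x)}\Big)+\bigO\big(N^{-1}e^{-N\Re g(x)}\big).
\end{align*}
\item Let $x_0$ be an endpoint of $\Sigma$ and $s_0=S(x_0)$. Suppose that $\min_j|s_0-a_j|\ge\epsilon$ and $|X''(s_0)|\ge\epsilon$, and let $\beta\in\R$ satisfy $\beta^3=X''(s_0)/2$. For $z=x_0+\beta N^{-2/3}y$ with $y$ real and bounded,
\begin{align*}
p(z)&=\frac{\sqrt{2\pi\tau'(s_0)}}{|\beta|}N^{1/6}\,\Pi(s_0)e^{N(W(s_0)-s_0z+V(z))}\big(\Ai(y)+\bigO(N^{-1/3})\big),\\
Q(z)&=\frac{\sqrt{\tau'(s_0)}}{\sqrt{2\pi}\,\beta}N^{1/6}\,\frac{e^{N(s_0z-W(s_0))}}{\Pi(s_0)}\big(\Ai(y)+\bigO(N^{-1/3})\big).
\end{align*}
\end{enumerate}
\end{cor}

The second illustration concerns the equispaced source itself. When $N$ is of order $n^2$, the Airy behaviour at the edge and the cosine behaviour of $Q$ in the bulk are replaced by other limits.

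\begin{cor}\label{cor:strong}
Let $V$ be as in \eqref{hyp}, $a_j=(j-1)/n$, and $N/n^2\to\lambda\in(0,\infty)$. Choose $k=k(n)$ with $a_k\to a$, and suppose that either
\begin{enumerate}[label=(\roman*)]
\item $\min(k,n-k)\to\infty$, in which case let $\varphi(u)=\sin(\pi u)/\pi$, or
\item $k=n$, in which case let $\varphi(u)=e^{-\gamma_Eu}/\Gamma(u)$, with Euler's constant $\gamma_E$ and the gamma function.
\end{enumerate}
Let $V'(x_*)=a$, $\vartheta=\lambda/V''(x_*)$ and $x_k=W'(a_k)+\frac1N\sum_{j\ne k}(a_k-a_j)^{-1}$. For $z=x_k+ny/N$, locally uniformly in $y\in\C$,
\begin{align*}
\frac{n^2e^{N(a_kz-V(z))}}{NF'(a_k)}\,p(z)&\to\frac1{2\pi i}\int_{i\R}\varphi(u)e^{\vartheta u^2/2-uy}du,&
\frac{Q(z)}{\gamma_ke^{Na_kz}}&\to\sum_{l:\,\varphi(l)=0}\frac{e^{ly-\vartheta l^2/2}}{\varphi'(l)} .
\end{align*}
\end{cor}

The limit of $Q$ is a Jacobi theta function in case (i) and a deformed exponential function in case (ii). The corresponding transition is known in exactly solvable models \cite{Joh,ABK,LWW}.

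Finally, the convexity hypothesis cannot be removed from Theorem \ref{thm:main}. Part (a) implies that $F/\Pi$ has no zeros in a fixed complex neighbourhood of $[-K,K]$, and this alone forces convexity.

\begin{thm}\label{thm:sharp}
Let $V$ be real analytic with $V(x)/|x|\to\infty$ as $x\to\pm\infty$, and take $n=1$, $a_1=0$. Suppose that every compact real interval has a complex neighbourhood in which $F/\Pi$ has no zeros for all large $N$. Then $V''>0$ on $\R$.
\end{thm}

\begin{rmk}
Among fields with $\liminf_{|x|\to\infty}V''(x)>0$, which include all confining polynomials, Theorem \ref{thm:main} therefore holds for all $K$ exactly when $V$ is strongly convex. For an individual source, convexity is not necessary. The theorem of \cite{CW14} also covers non-convex one-cut regular fields for the equispaced source with $N=n$, and we do not recover that case.
\end{rmk}

\subsubsection*{Outline}

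Theorem \ref{thm:field} is proved in Section \ref{sec:field}. Sections \ref{sec:II} and \ref{sec:I} contain the analysis of $p$ and of $Q$. The remaining results are derived from it in Section \ref{sec:proofs}. A technical lemma on the zeros of $p$ and $Q$ is proved in the Appendix.

\medskip

The main new feature of the proof is that it needs no local parametrices. We evaluate the Laplace transform $F$ of the unknown polynomial along a curve which stays away from the spectrum. The argument principle then shows that $F$ has no zeros inside this curve other than the $a_j$. This gives a scalar additive Riemann--Hilbert problem with a small jump, which we solve in the $\zeta$-plane. The passage to the $\zeta$-plane is modelled on the use of $\mathbf J$ in \cite{CW14}.

\section{Construction of the dual field}\label{sec:field}

\subsection{The $g$-function}

In this subsection the parameters $b_j$ and $\kappa_j>0$ are arbitrary, and $\kappa=\sum\kappa_j$. We have $\Im J(\zeta)=(1-\Lambda(\zeta))\Im\zeta$. For $\zeta,\xi\notin D$, the Cauchy--Schwarz inequality gives
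\begin{equation}\label{Jbounds}
|J(\zeta)-\zeta|\le\sqrt\kappa,\qquad |J(\zeta)-J(\xi)|\le2|\zeta-\xi| .
\end{equation}
Outside $\overline D$ we have $|J'-1|\le\Lambda<1$. For $\zeta\in\partial D$, the relation $\Lambda(\zeta)=1$ gives
\begin{equation}\label{Jprime}
J'(\zeta)=2i\Im\zeta\sum_j\frac{\kappa_j}{|\zeta-b_j|^2(\zeta-b_j)},\qquad
\Re J'(\zeta)=2(\Im\zeta)^2\sum_j\frac{\kappa_j}{|\zeta-b_j|^4}.
\end{equation}
Only finitely many points of $\partial D$ are real. Since $\Lambda$ decreases with $|\Im\zeta|$, the open segment between a non-real $\xi\in\partial D$ and $\bar\xi$ lies in $D$.

\begin{lem}\label{lem:G}
The function $G=V'-\sigma\circ\omega$ extends to $\C\setminus\Sigma$ as the Cauchy transform of the density $\rho\ge0$ in \eqref{rho}. Moreover,
\begin{equation}\label{key}
\Re G'(z)\le\frac1{2\pi}\int_\Sigma\frac{\Im z}{|z-y|^2}V''(y)\,dy,\qquad z\in\C^+ .
\end{equation}
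\end{lem}

\begin{proof}
Move the contour in \eqref{sigma} across $\omega(z)$. This gives
\[
G(z)=-\frac1{2\pi i}\oint\frac{V'(u)\omega'(u)}{\omega(u)-\omega(z)}\,du,
\]
where the contour surrounds $\Sigma$ but not $z$. Hence $G$ is analytic off $\Sigma$ and is $\bigO(1/z)$ at infinity. For $z\in\C^+$, we integrate by parts and collapse the contour onto $\Sigma$ to get
\[
G(z)=\int_\Sigma V''(y)G_y(z)\,dy,\qquad G_y(z)=\frac1{2\pi i}\log\frac{\omega(z)-\bar\xi}{\omega(z)-\xi},\qquad\xi=\omega_+(y),
\]
with the principal logarithm. The function $G$ is continuous up to $\R$, so it is the Cauchy transform of $-\Im G_+/\pi=\rho\ge0$.

Fix $y$ with $\xi\notin\R$. The harmonic function $\Re G_y$ is bounded, so it is the Poisson integral of its boundary values. These are continuous except at $y$. There they jump by $+\frac12$, because $J'(\xi)\ne0$ by \eqref{Jprime}. Thus \eqref{key} follows if we show that their derivative is non-positive outside a finite set.

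With $\zeta=\omega_+(x)$ and $t(\zeta)=(\zeta-\xi)(\zeta-\bar\xi)$, we have $G_y'(x)=-\Im\xi/(\pi J'(\zeta)t(\zeta))$. If $x\notin\Sigma$, then $J'(\zeta)$ and $t(\zeta)$ are positive. If $\zeta\in\partial D\setminus\R$, we use \eqref{Jprime} and the identity
\[
\Im\frac{t(\zeta)}{\zeta-b}=\Big(1-\frac{|\xi-b|^2}{|\zeta-b|^2}\Big)\Im\zeta,\qquad b\in\R,
\]
to obtain
\[
\Re\big(J'(\zeta)t(\zeta)\big)=2(\Im\zeta)^2\Big(\sum_j\frac{\kappa_j|\xi-b_j|^2}{|\zeta-b_j|^4}-1\Big).
\]
By Cauchy--Schwarz, the sum is at least $\Lambda(\zeta)^2/\Lambda(\xi)=1$. So $\Re G_y'(x)\le0$ in both cases.
\end{proof}

Geometrically, the last step expresses the hyperbolic convexity of $\C^+\setminus\overline D$; compare Solynin \cite{Sol}.

\begin{lem}\label{lem:univ}
Suppose that $\Sigma\subset[-R+1,R-1]$. There is $\delta_0>0$, depending only on $V$ and $R$, such that for $\delta\le\delta_0$ we have $\Re S'\ge c/4$ in $\cR\setminus\Sigma$, and $\sigma$ is univalent inside $\omega(\partial\cR)$. The function $U=V-\Re g$ is $C^1$ on $\R$, and $U(x)-cx^2/8$ is convex.
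\end{lem}

\begin{proof}
Enlarge the range of integration in \eqref{key} to $[-R-3,R+3]$. The right-hand side then no longer depends on the parameters, and it tends to $V''(\Re z)/2$ as $\Im z\to0$, uniformly for $|\Re z|\le R+2$. This proves the bound on $S'=V''-G'$. The convexity follows from $U'=\Re S_+$, together with $G'<0$ on $\R\setminus\Sigma$.

Since $\Re S'>0$, the function $S$ is injective on the convex set $\cR\cap\C^+$. There $\Im S>0$, because $\Im V'>0$ for small $\delta$ and $\Im G\le0$. The lower half is symmetric, and on real points $S=U'$ is strictly increasing. So $\sigma$ is injective on the Jordan curve $\omega(\partial\cR)$, and hence inside it by the argument principle.
\end{proof}

\subsection{Proof of Theorem \ref{thm:field}}

\paragraph{A priori bounds}
For real $b$, the function $1/(\omega(u)-b)$ maps $\C^+$ into the lower half plane and behaves like $1/u$ at infinity. It is therefore the Cauchy transform of a probability measure $\pi_b$, which is supported on $\Sigma$ when $b\in D$. Integrating by parts in \eqref{sigma},
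\[
\sigma'(b)=\frac1{2\pi i}\oint\frac{V''(u)}{\omega(u)-b}\,du=\int V''d\pi_b\ge c .
\]
Hence any solution of \eqref{system} has $\kappa\le T/c$, $b_1<\dots<b_m$ and $b_m-b_1\le2K/c$. By \eqref{Jbounds}, $\Sigma\subset[b_1-2\sqrt\kappa,b_m+2\sqrt\kappa]$. At $x=b_m+2\sqrt\kappa+1$ we have $G(x)>0$ and $\omega(x)>b_m$, so $V'(x)>\sigma(b_m)\ge-K$. In the same way $V'(b_1-2\sqrt\kappa-1)<K$. Thus the $b_j$ and $\Sigma$ lie in an interval depending only on $V,K,T$, and $c\le\sigma'(b_j)\le C$.

\paragraph{Non-degeneracy}
Let a dot denote the derivative along a vector $(\dot b,\dot\kappa)$ which annihilates the left-hand sides of \eqref{system} at a solution. Put $\Xi=\dot\sigma J'-\dot J\sigma'$. Near $b_j$, the function $J$ equals $\kappa_j\sigma'(b_j)/(\sigma(\zeta)-\sigma(b_j))$ plus a term analytic in $\zeta$ and in the parameters. The singular term does not contribute to $\Xi$, so $\Xi$ is analytic near $\overline D$.

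Outside $\overline D$ we have $\sigma=V'\circ J-\mathcal G$ with $\mathcal G=G\circ J$. Hence $\Xi=\dot J\mathcal G'-\dot{\mathcal G}J'$ is analytic there and vanishes at infinity. By Liouville's theorem, $\Xi=0$.

Now $\sigma'\ne0$ on $\overline D$ by Lemma \ref{lem:univ}, and $J'\ne0$ outside $\overline D$. So $\dot J/J'=\dot\sigma/\sigma'$ is entire, and it vanishes at infinity. Therefore $\dot J=0$, which means $\dot b=\dot\kappa=0$.

\paragraph{Existence and uniqueness}
Replace $N$ by $N/\theta$ with $0<\theta\le1$, and write $\kappa_j=\theta n_jk_j/N$. The system becomes $\sigma(b_j)=\alpha_j$, $k_j\sigma'(b_j)=1$. It is analytic in $(\theta,b,k)$ up to $\theta=0$, since the contour in \eqref{sigma} can be kept fixed locally. At $\theta=0$ we have $\sigma=V'$, and there is exactly one solution, which is non-degenerate. The solutions for $\theta\in[0,1]$ form a compact set, and all are non-degenerate. Their number is thus independent of $\theta$. This proves (a), and shows that the solution is continuous in $N$.

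\paragraph{The function $W$}
By \eqref{system}, $X$ has only simple poles, at the points $\alpha_j$, with residues $n_j/N$. So $X-\Pi'/(N\Pi)$ is analytic inside $S(\partial\cR)$. Also $X(S(z))=z$, whence
\[
\oint_{\partial\cR}G\,dz=-\oint_{\partial\cR} S\,dz=\oint_{S(\partial\cR)} X(s)\,ds=2\pi i\,\frac nN .
\]
This gives the mass of $\rho$. Let $W$ be the antiderivative of $X-\Pi'/(N\Pi)$, real on the real axis, for which \eqref{W} holds at $z=R+1$. Both sides of \eqref{W} have logarithmic derivative $NzS'(z)$, so the identity holds in the upper and lower halves of $\cR$. Its left-hand side is analytic in $\cR\setminus\Sigma$, so $e^{Ng}$ is single-valued. \qed

\medskip

We fix $R\ge1$ so large that $\Sigma\subset[-R+1,R-1]$, that $R\ge R_0+1$ with $R_0$ from Lemma \ref{lem:zeros} below, and that $\pm V'(\pm R)\ge K+2T+2$. The maximum principle for $\sigma$, applied with $\delta=\delta_0$, shows that $S$ is uniformly bounded, say $|S|\le C_0/2$. Hence $G$ is uniformly bounded in $\C\setminus\Sigma$, and $\Re g$ is uniformly Lipschitz. We then fix $\delta\le\min(\delta_0,1)$ so small that
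\begin{equation}\label{delta}
C_0\delta\le\frac c{32},\qquad \pm\Re S(z)\ge K+T+1\quad\text{for }z\in\cR,\ \pm\Re z\ge R .
\end{equation}

\section{Asymptotic analysis for the type II multiple orthogonal polynomials}\label{sec:II}

\subsection{Preliminary estimates}

The following lemma is proved in the Appendix.

\begin{lem}\label{lem:zeros}
There is $R_0$, depending only on $V,K,T$, with the following properties. The polynomial $p$ has $n$ real zeros, all in $[-R_0,R_0]$. On $\R$ we have $Q=qH$, where $q$ is a monic polynomial with $n-1$ real zeros, all in $[-R_0,R_0]$, and where $H>0$ and $|H'|\le NKH$. The probability density $w=q^2He^{-NV}$ satisfies $w(x)\le e^{-cNx^2/4}$ for $|x|\ge R_0$.
\end{lem}

Define the phase function
\[
\psi_s(u)=g(u)-V(u)+su,\qquad \psi_s'(u)=s-S(u).
\]
On the real line, $\Re\psi_s(x)=x\Re s-U(x)$ is strongly concave. Its maximum point $x_s$ is a uniformly Lipschitz function of $\Re s$.

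Let $s=S(z)$ with $z\in\cR\setminus\Sigma$. Then $\Re\psi_s$ is $C_0$-Lipschitz in $\cR$. For real $v$, as long as the points stay in $\cR$, Lemma \ref{lem:univ} gives
\begin{align}
\Re\psi_s(z+v)&\le\Re\psi_s(z)-cv^2/8,\label{hor}\\
\Re\psi_s(z+iv)&\ge\Re\psi_s(z)+cv^2/8.\label{ver}
\end{align}
The second inequality remains true across $\Sigma$, because there $\Im S$ jumps by $2\pi\rho\ge0$.

Let $\cL_z$ be the contour consisting of the real half-lines $|x|\ge R+2$, the horizontal chord of $\cR$ through $z$, and two vertical segments joining them. Suppose that $|\Re z|\le R+1$. By \eqref{delta} and \eqref{hor}, $\Re\psi_s(\pm(R+2))<\Re\psi_s(\Re z)$, so $|x_s|<R+2$. Using \eqref{hor} on the chord, \eqref{delta} on the segments and strong concavity on the half-lines, we get
\begin{equation}\label{descent}
\Re\psi_s(u)\le\Re\psi_s(z)-c'|u-z|^2,\qquad u\in\cL_z .
\end{equation}

We work on the ellipses $\Gamma_r=\{R\cosh(r+i\theta):\theta\in\R\}$, $0<r\le r_0$. Here $r_0$ is fixed so that $\Gamma_{r_0}$ lies in $\{|\Re z|<R+1,\ |\Im z|<\delta/2\}$. Let $\Omega_r$ be the interior of $S(\Gamma_r)$. By \eqref{delta} and the bound $|\Im S|\ge c|\Im z|/4$, it contains a fixed neighbourhood of $[-K,K]$.

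By \eqref{Jbounds} and Cauchy's estimates, $\omega'$ and $S'$ are bounded above and away from zero on $\Gamma_r$. The same then holds for $\sigma'=S'/\omega'$ on $\omega(\Gamma_r)$, and hence inside it. All square roots are taken positive at real points to the right of $\Sigma$, or of its image. The curves $\omega(\Gamma_r)$ have bounded length, and by \eqref{Jbounds} two of them are a fixed distance apart. So Cauchy's formula gives the following.

\begin{lem}\label{lem:split}
Let $f_1$ be analytic inside $\omega(\Gamma_r)$, and let $f_2$ be analytic outside it with $f_2(\infty)=0$. Suppose that both are continuous up to the curve, and that $|f_1-f_2|\le\epsilon$ on it. Then $|f_1|\le C\epsilon$ inside $\omega(\Gamma_{r'})$ for $r'<r$, and $|f_2|\le C\epsilon$ outside $\omega(\Gamma_{r'})$ for $r'>r$. The constant depends on $r$ and $r'$.
\end{lem}

\subsection{The leading order}

Define $E$ by the first identity in \eqref{asF}. It is analytic inside $S(\partial\cR)$, since $F$ is divisible by $\Pi$. Write
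\[
p=e^{Ng}P,\qquad P=e^{Nd},
\]
where $d$ is analytic off $[-R+1,R-1]$ and $d(\infty)=0$. Put $\|d\|_r=\max_{\Gamma_r}|d|$. Both $N^{-1}\log p$ and $g$ are potentials of measures of mass $n/N$, so
\begin{equation}\label{trivial}
\|d\|_r\le C_r\,n/N\le C_rT .
\end{equation}
By \eqref{W}, for $z\in\Gamma_r$ and $s=S(z)$,
\begin{equation}\label{Eint}
E(s)=\sqrt{\frac N{2\pi}}\int_{\cL_z}p(u)e^{N(su-V(u)-\psi_s(z))}du .
\end{equation}

\begin{prop}\label{prop:boot}
For each $r\le r_0$ we have $\|d\|_r=\bigO(N^{-1})$. Moreover, uniformly in $u\in\C$,
\begin{equation}\label{upper}
|p(u)|\le e^{N(\Re g(u)+o(1))}.
\end{equation}
\end{prop}

\begin{proof}
Fix $r$. By the three circles theorem, $\log\|d\|_r$ is convex in $r$. In view of \eqref{trivial}, if $\|d\|_r$ is small then $d$ is small outside any given ellipse, and
\begin{equation}\label{circles}
\epsilon:=\|d\|_{7r/8}\le\|d\|_r^{3/4}\|d\|_{r/2}^{1/4}\le C\|d\|_r^{3/4}.
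\end{equation}
Since $p$ has real zeros, $|p(u)|\le|p(\Re u+i\eta)|$ for $|\Im u|\le\eta$. As $\Re g$ is Lipschitz, it follows that
\begin{equation}\label{upper0}
\sup_\C\big(N^{-1}\log|p|-\Re g\big)\ \text{ is below any given positive number if $\|d\|_r$ is small enough.}
\end{equation}

Suppose now that $\|d\|_r\le\epsilon_0$ and $N\ge N_0$, with $\epsilon_0$ small and $N_0$ large. Take $z\in\Gamma_{15r/16}$ and $s=S(z)$. In a disc of fixed radius about $z$, the function $d$ and its derivatives are $\bigO(\epsilon)$. So in this disc $\Re(\psi_s+d)''\le-c/8$, and $\psi_s+d$ has a critical point $z_*=z+\bigO(\epsilon)$ with critical value $\psi_s(z)+d(z)+\bigO(\epsilon^2)$.

Move the part of $\cL_z$ in the disc to the horizontal line through $z_*$. By \eqref{descent} and \eqref{upper0}, the rest of the contour in \eqref{Eint} gives an exponentially smaller contribution. Laplace's method yields
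\[
E(S(z))=\big(S'(z_*)-d''(z_*)\big)^{-1/2}\,e^{N(\psi_s(z_*)-\psi_s(z)+d(z_*))}\big(1+\bigO(N^{-1})\big).
\]
The first and last factors lie in the right half plane. Therefore
\[
E(S(z))=\exp\big(N(d(z)+e(z))\big),\qquad e(z)=\bigO(\epsilon^2+N^{-1}),
\]
where $e$ is a continuous single-valued function on $\Gamma_{15r/16}$.

Thus $E$ has winding number zero along $\partial\Omega_{15r/16}$, and so it has no zeros inside. It has an analytic logarithm there, with boundary values $N(d+e)$. Apply Lemma \ref{lem:split} to $f_1=N^{-1}\log E\circ\sigma$ and $f_2=d\circ J$. With \eqref{circles} we obtain
\[
\|d\|_r\le C\big(\|d\|_r^{3/2}+N^{-1}\big).
\]
After decreasing $\epsilon_0$ and increasing $N_0$, we have shown that for $N\ge N_0$,
\[
\|d\|_r\le\epsilon_0\quad\text{implies}\quad\|d\|_r\le2C/N<\epsilon_0 .
\]

Now keep $n$ and $A$ fixed, and let $N$ range over $[\max(N_0,n/T),\infty)$. The quantity $\|d\|_r$ is continuous in $N$, and it tends to $0$ as $N\to\infty$ by \eqref{trivial}. Hence $\|d\|_r\le2C/N$ on the whole range. Finally, \eqref{upper} follows from \eqref{upper0}.
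\end{proof}

\subsection{The complete expansion}\label{sec:expansion}

By Proposition \ref{prop:boot}, $P$ and $1/P$ are bounded outside each $\Gamma_r$. We can therefore treat $P$ as an amplitude in \eqref{Eint}. Laplace's method gives, on each $\Gamma_r$,
\begin{equation}\label{laplace}
\sqrt{S'}\,E\circ S=\sum_{k=0}^{l-1}N^{-k}L_kP+\bigO(N^{-l}).
\end{equation}
Here $L_0$ is the identity, and $L_k$ is the usual differential operator of order $2k$, whose coefficients are polynomials in $1/S',S'',S''',\dots$

Define $E_k$, analytic in $\Omega_{r_0}$, and $P_k$, analytic off $[-R,R]$ with $P_k(\infty)=\delta_{k,0}$, by
\begin{equation}\label{rec}
\sqrt{\sigma'}\,E_k\circ\sigma-\sqrt{J'}\,P_k\circ J=\sqrt{J'}\sum_{j=1}^k(L_jP_{k-j})\circ J\qquad\text{on }\omega(\Gamma_r).
\end{equation}
A Cauchy integral of the right-hand side solves this equation uniquely. The solution does not depend on $r$, and it is uniformly bounded in $\Omega_{r}$ and outside $\Gamma_r$, respectively, for $r<r_0$. For $k=0$ both terms on the left equal $1$, so $E_0=\sqrt{\tau'}$ and $P_0=\sqrt{\omega'}$.

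Suppose that $P=\sum_{k<l}N^{-k}P_k+\bigO(N^{-l})$ outside every ellipse, as is true for $l=0$. By Cauchy's estimates this relation can be differentiated. Then \eqref{laplace} and \eqref{rec} show that
\[
f_1=\sqrt{\sigma'}\Big(E-\sum_{k\le l}N^{-k}E_k\Big)\circ\sigma\qquad\text{and}\qquad f_2=\sqrt{J'}\Big(P-\sum_{k\le l}N^{-k}P_k\Big)\circ J
\]
differ by $\bigO(N^{-l-1})$ on each $\omega(\Gamma_r)$. By Lemma \ref{lem:split}, both are $\bigO(N^{-l-1})$. By induction, for all $l$ and all $r<r_0$,
\begin{equation}\label{expand}
E=\sum_{k<l}N^{-k}E_k+\bigO(N^{-l})\ \text{ in }\Omega_r,\qquad P=\sum_{k<l}N^{-k}P_k+\bigO(N^{-l})\ \text{ outside }\Gamma_r .
\end{equation}

\section{Asymptotic analysis for the type I multiple orthogonal polynomials}\label{sec:I}

\subsection{Preliminary estimates}

The counterpart of $p$ in this section is
\begin{equation}\label{Psi}
\Psi(z)=\int_\R\frac{Q(x)e^{-NV(x)}}{z-x}\,dx=\mathbb E\,\frac1{\det(z-M)},\qquad z\notin\R .
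\end{equation}
The second equality is known \cite{DF}. Indeed, $1/\det(z-M)$ is the divided difference of $x\mapsto1/(z-x)$ at the eigenvalues of $M$. By Andr\'eief's identity, the mean of the divided difference of a function $f$ is $\int fQe^{-NV}dx$.

We use two standard results.
\begin{itemize}
\item \emph{Concentration} \cite[Sections 2.3 and 4.4]{AGZ}. If $V''\ge c$, and $f(M)$ is real and $L$-Lipschitz in the Hilbert--Schmidt norm, then $\mathbb Ee^{f-\mathbb Ef}\le e^{L^2/(2cN)}$ under \eqref{prob}.
\item \emph{Levinson's theorem} \cite[Chapter VII]{Koosis}. Let $\mathcal M\ge e$ be decreasing with $\int_0^1\log\log\mathcal M(y)\,dy<\infty$. The analytic functions on a rectangle which satisfy $|f(x+iy)|\le\mathcal M(|y|)$ are locally uniformly bounded.
\end{itemize}
The first, applied to $f=\pm\log|\det(z-M)|$ with $L=\sqrt n/|\Im z|$, gives
\begin{equation}\label{conc}
|p(z)\Psi(z)|\le\exp\frac{T}{c(\Im z)^2}.
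\end{equation}

\begin{lem}\label{lem:Qbounds}
We have
\begin{equation}\label{Qbound}
|Q(x)|e^{-NU(x)}\le e^{o(N)}\ \text{ for }x\in\R,\qquad |Q(x)|e^{-NU(x)}\le e^{-cNx^2/8}\ \text{ for }|x|\ge R .
\end{equation}
For $u\in\cR\setminus\R$,
\begin{equation}\label{Psibound}
|\Psi(u)|\le e^{-N\Re g(u)+o(N)}\log\frac2{|\Im u|},\qquad p(u)\Psi(u)=\chi(u)+\bigO\Big(e^{-c'N}\log\frac2{|\Im u|}\Big),
\end{equation}
where $\chi$ is analytic off $[-R,R]$, $\chi(\infty)=1$, and $\chi$ is uniformly bounded outside each $\Gamma_r$.
\end{lem}

\begin{proof}
Let $q,H,w$ be as in Lemma \ref{lem:zeros}. By \eqref{orthoI}, $q(z)\Psi(z)=\int w(x)\,dx/(z-x)$. On compact subsets of $\C\setminus\R$, the imaginary part of this integral is bounded away from zero. So \eqref{conc} gives $|q/p|\ge c'$ there.

The functions $N^{-1}\log|zq(z)/p(z)|$ are harmonic and locally bounded off $[-R+1,R-1]$, and they vanish at infinity. Every limit point is non-negative, hence zero by the minimum principle. By Proposition \ref{prop:boot} and normality, $d$ also tends to zero on this domain. Therefore
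\begin{equation}\label{qas}
N^{-1}\log|zq(z)|=\Re g(z)+o(1)
\end{equation}
uniformly at any fixed distance from $[-R+1,R-1]$. Since $|Q|e^{-NU}=we^{N\Re g}/|q|$, the second bound in \eqref{Qbound} follows.

Now let $|x|\le R$. As for $p$, we have $|q(x)|\le e^{N(\Re g(x)+o(1))}$. For small $\eta>0$, Jensen's inequality shows that the mean of $\log w$ over $[x,x+\eta]$ is at most $\log(1/\eta)$. Also
\[
\int_\R\log\left|\frac{q(y+i\eta^2)}{q(y)}\right|dy=\pi(n-1)\eta^2,
\]
with a non-negative integrand. So by \eqref{qas}, the mean of $\log|q|$ over $[x,x+\eta]$ is at least $N(\Re g(x)-C\eta-o(1))$. The function $\log(He^{-NV})$ is $CN$-Lipschitz on this interval, so
\[
H(x)e^{-NV(x)}\le e^{N(-2\Re g(x)+C\eta+o(1))}.
\]
As $\eta$ is arbitrary, \eqref{Qbound} is proved.

For $\Im u>0$, \eqref{orthoI} gives
\[
\Psi(u)=\frac1{q(u+i\eta)}\int_\R\frac{q(x+i\eta)Q(x)e^{-NV(x)}}{u-x}\,dx .
\]
Insert \eqref{Qbound} and \eqref{qas}, and let $\eta\to0$. This proves the first part of \eqref{Psibound}; the lower half plane is symmetric.

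Again by \eqref{orthoI}, $p(u)\Psi(u)=1+\int_\R p(x)Q(x)e^{-NV(x)}dx/(u-x)$. Define $\chi$ by restricting this integral to $[-R,R]$. The remainder is estimated by \eqref{upper} and \eqref{Qbound}. By \eqref{conc}, $|\chi(u)|\le C\exp(C/(\Im u)^2)$ in $\cR$. Levinson's theorem bounds $\chi$ on $\Gamma_r$, and the maximum principle bounds it outside.
\end{proof}

For $s\notin\{a_1,\dots,a_n\}$, let $Y_s\in\cE$ be the solution of $sY_s-Y_s'/N=Q$. Then $\Pi(s)Y_s(x)$ is a polynomial in $s$, and $Y_s(x)\to0$ as $s\to\infty$. Moreover,
\begin{equation}\label{Yprop}
\frac{\partial}{\partial x}\big(e^{-Nsx}Y_s(x)\big)=-NQ(x)e^{-Nsx},\qquad
Q(z)=\frac1{2\pi i}\oint_\cC e^{Ns(z-x)}Y_s(x)\,ds
\end{equation}
for every $x$. The second formula is the holomorphic functional calculus for $N^{-1}d/dx$ on $\cE$.

\begin{lem}\label{lem:Y}
For $z\in\Gamma_r$ with $r<r_0$, $s=S(z)$ and $x=\Re z$, we have $|e^{-Nsx}Y_s(x)|\le e^{-N(\Re\psi_s(z)+c')}$.
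\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{Ybound}
|Y_s(x)|\le e^{N(U(x)+o(1))}\qquad\text{for }|x|\le R+2,\ s\in\partial\Omega_r .
\end{equation}
Integrate the first formula of \eqref{Yprop} from $x_s$ to $y$, multiply by $p(y)e^{N(sy-V(y))}$, and integrate in $y$. By \eqref{orthoII} applied to $Y_s$,
\[
F(s)e^{-Nsx_s}Y_s(x_s)=N\int_\R p(y)e^{N(sy-V(y))}\int_{x_s}^yQ(u)e^{-Nsu}\,du\,dy .
\]
For $u$ between $x_s$ and $y$ we have $\Re\psi_s(y)\le\Re\psi_s(u)-c(y-u)^2/8$. So by \eqref{upper} and \eqref{Qbound}, the right-hand side is at most $e^{o(N)}$ in modulus.

Let $s\in\partial\Omega_{r'}$ with $r'<r$, and let $|x|\le R+2$. By \eqref{W}, \eqref{expand}, \eqref{hor} and the Lipschitz bound on $\Re\psi_s$,
\[
|F(s)|\ge e^{N(\Re\psi_s(x)-Cr'-o(1))},
\]
with $C$ independent of $r'$. By concavity and \eqref{Qbound}, the change of $e^{-Nsu}Y_s(u)$ between $u=x_s$ and $u=x$ is at most $e^{-N\Re\psi_s(x)+o(N)}$. Hence $|Y_s(x)|\le e^{N(U(x)+Cr'+o(1))}$ on $\partial\Omega_{r'}$. By the maximum principle in $s$, this also holds outside $\Omega_{r'}$. Letting $r'\to0$ proves \eqref{Ybound}.

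Now take $z,s,x$ as in the lemma. If $|x|\le R$, then $|\Im z|$ is bounded below, and the claim follows from \eqref{Ybound} and \eqref{ver}. If $x\ge R$, then $\Re s\ge K+T+1$ by \eqref{delta}, while $|Q'/Q|\le N(K+T)$ on $[R,\infty)$ by Lemma \ref{lem:zeros}. Thus
\[
|Y_s(x)|=N\Big|\int_x^\infty e^{Ns(x-u)}Q(u)\,du\Big|\le|Q(x)|,
\]
and the claim follows from the second bound in \eqref{Qbound} and \eqref{ver}. The case $x\le-R$ is symmetric.
\end{proof}

\subsection{The dual Laplace transform}

For $|x|\le R+2$, define
\begin{equation}
\hat F_x(s)=e^{-Nsx}Y_s(x)+\frac N{2\pi i}\int_{x-i\delta}^{x+i\delta}k_s(u)\,du,\qquad k_s(u)=\Psi(u)e^{N(V(u)-su)} .
\end{equation}
The integral is entire in $s$, and so is $F\hat F_x$. On the real line $\Psi_+-\Psi_-=-2\pi iQe^{-NV}$. This jump cancels the $x$-derivative of the first term, given by \eqref{Yprop}. Therefore
\begin{equation}\label{dxF}
\frac{\partial}{\partial x}\hat F_x(s)=\frac N{2\pi i}\big(k_s(x+i\delta)-k_s(x-i\delta)\big).
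\end{equation}

We show that this derivative is negligible. Let $z\in\Gamma_r$ and $s=S(z)$. By \eqref{hor} and the Lipschitz bound,
\[
|x_s-\Re z|\le C\sqrt r,\qquad |\Re\psi_s(x_s)-\Re\psi_s(z)|\le Cr,
\]
with $C$ independent of $r$. By \eqref{ver}, $\Re\psi_s(\Re z\pm i\delta)\ge\Re\psi_s(z)+c\delta^2/32$. So there is a fixed $r_1<r_0$ such that, for $r\le r_1$,
\begin{equation}\label{gap}
\Re\psi_s(x\pm i\delta)\ge\Re\psi_s(x_s)+c\delta^2/64\qquad\text{for all $x$ between $x_s$ and $\Re z$.}
\end{equation}
For $x=x_s$ and fixed $\Re s$, both sides are affine in $\Im s$. Hence \eqref{gap} with $x=x_s$ extends to all $s\in\overline\Omega_{r_1}$. Now $|F(s)|\le e^{N\Re\psi_s(x_s)+o(N)}$ by \eqref{upper}. Together with \eqref{Psibound}, this gives
\begin{equation}\label{small}
F(s)k_s(x\pm i\delta)=\bigO(e^{-c'N})
\end{equation}
for all these pairs $(s,x)$.

The function $h_0(s)=F(s)\hat F_{x_s}(s)$ is Lipschitz on $\overline\Omega_{r_1}$. By \eqref{dxF} and \eqref{small}, $\bar\partial h_0=\bigO(e^{-c'N})$ almost everywhere. Subtracting the area Cauchy transform of $\bar\partial h_0$, we obtain an analytic function $h$ on $\Omega_{r_1}$ with
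\begin{equation}\label{h}
h(s)=F(s)\hat F_{x_s}(s)+\bigO(e^{-c'N}).
\end{equation}
We define $\hat E=h/E$.

\subsection{The complete expansion}

Let $z\in\Gamma_r$ with $r<r_1$, and let $s=S(z)$. By \eqref{dxF} and \eqref{small}, we may replace $x_s$ by $\Re z$ in \eqref{h}. The first term of $\hat F_{\Re z}(s)$ is negligible by Lemma \ref{lem:Y}. By \eqref{ver} and \eqref{Psibound}, so is the part of the integral outside a small disc about $z$. Inside the disc, up to a negligible error,
\[
k_s=e^{-N\psi_s}\hat P,\qquad \hat P=\chi/P .
\]
The function $\hat P$ is analytic and bounded outside each ellipse, and $\hat P(\infty)=1$. We thus have the same Laplace integral as in \eqref{laplace}, but with $N$ replaced by $-N$ and with a vertical path. Since $F(s)=\sqrt{2\pi/N}\,e^{N\psi_s(z)}E(s)$, we get
\[
\sqrt{S'}\,\hat E\circ S=\sum_{k=0}^{l-1}(-N)^{-k}L_k\hat P+\bigO(N^{-l})\qquad\text{on }\Gamma_r .
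\]
The induction of Section \ref{sec:expansion} now gives
\begin{equation}\label{expandhat}
\hat E=\sum_{k<l}(-N)^{-k}E_k+\bigO(N^{-l})\qquad\text{in }\Omega_r,\ r<r_1 .
\end{equation}

\section{Proof of main results}\label{sec:proofs}

We take $\Gamma=\Gamma_{r_1/2}$. Theorem \ref{thm:main}(a) is then \eqref{expand}. Write $\Phi=W+N^{-1}\log\Pi$, so that $\Phi'=X$, and $\Phi(s)=\psi_s(u)$ for $s=S(u)$. By \eqref{ver},
\begin{equation}\label{path}
\Re\big(\Phi(S(u))-S(u)z\big)\le\Re\big(g(z)-V(z)\big)-\frac c8|u-z|^2\qquad\text{if }\Re u=\Re z .
\end{equation}

\subsection{The asymptotics of $p$}

Let $\eta$ be so small that the points $z_\pm$ lie inside $\Gamma$, and put $s_\pm=S(z_\pm)$. By Fubini's theorem,
\[
\frac N{2\pi i}\int_{s_-}^{s_+}F(s)e^{-Nsz}ds=\frac1{2\pi i}\int_\R p(u)e^{-NV(u)}\,\frac{e^{Ns_+(u-z)}-e^{Ns_-(u-z)}}{u-z}\,du .
\]
Move the contour to $\cL_{z_+}$, and then move the term containing $s_-$ down to $\cL_{z_-}$. The residue at $u=z$ contributes $p(z)e^{-NV(z)}$. By \eqref{descent} and \eqref{upper}, the two remaining integrals are bounded by $e^{N\Re(\Phi(s_\pm)-s_\pm z)+o(N)}$. By \eqref{path}, this is at most $e^{N(\Re(g(z)-V(z))-c')}$. This proves (c).

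Outside any fixed ellipse, (b) follows from \eqref{expand}. For the remaining $z$, apply (c) with $\eta\le\epsilon/6$ and with the path $s=S(u)$, $u\in[z_-,z_+]$. The segment stays away from $\Sigma$. The phase $\Phi(S(u))-S(u)z$ has derivative $(u-z)S'(u)$ and satisfies \eqref{path}. Laplace's method gives
\[
p(z)=e^{Ng(z)}\big(\sqrt{S'(z)}\,E_0(S(z))+\bigO(N^{-1})\big),
\]
which is \eqref{outer}.

\subsection{The asymptotics of $Q$}

The expansion of $\hat E$ is \eqref{expandhat}. Let $|\Im z|\ne\delta$. By \eqref{dxF}, the one-form
\[
\hat F_x(s)e^{Nsz}\,ds+\frac1{2\pi i}\left[\frac{k_s(u)e^{Nsz}}{z-u}\right]_{u=x-i\delta}^{u=x+i\delta}dx
\]
is closed on $(\C\setminus\{a_j\})\times[-R-2,R+2]$. By \eqref{Yprop}, its integral over $\cC\times\{0\}$ is $2\pi iQ(z)$. The same is then true for the homotopic cycle $\{(s,x_s):s\in\cC\}$. On this cycle $|dx|\le C|ds|$, and \eqref{small} and \eqref{h} give
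\[
\left|Q(z)-\frac1{2\pi i}\oint_\cC\frac{h(s)}{F(s)}e^{Nsz}ds\right|\le e^{-c'N}\left(1+\frac1{\big||\Im z|-\delta\big|}\right)\oint_\cC\left|\frac{e^{Nsz}}{F(s)}\right||ds| .
\]
The logarithm of the left-hand side is subharmonic in $z$. Averaging it over a circle of radius $1/N$ replaces the factor in parentheses by $CN$, for every $z\in\C$. This proves \eqref{asQ}. At a simple eigenvalue $a_j$, the residue of $\hat F_x$ is $\gamma_j$. So $h_0(a_j)=\gamma_jF'(a_j)$, and \eqref{h} gives \eqref{coef}. Theorem \ref{thm:main} is proved. \qed

\subsection{Proof of Corollary \ref{cor:regular}}

The boundary of $\sigma(D)$ consists of the points $S_\pm(y)$, $y\in\Sigma$. Since $\Re S_\pm=U'$ is increasing, $\sigma(D)$ is the region between two graphs over the real axis. In its upper half, $\Im X=(1-\Lambda\circ\tau)\Im\tau<0$. The curve $\partial D$ is algebraic of degree at most $2n$, so the cycle $\cC_0=\partial\sigma(D)$ has length $\bigO(n)$. For real $x$ and $s=S_\pm(y)$,
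\begin{equation}\label{cycle}
\Re\big(sx-\Phi(s)\big)=U(y)+U'(y)(x-y)\le U(x)-\frac c8(x-y)^2 .
\end{equation}

(a) Since $\pi\rho(x)=\Im\sigma(\omega_+(x))$ and $\sigma'$ is bounded, we have $\Im\omega_+(x)\ge c'$. By \eqref{Jprime} and Cauchy--Schwarz, $\Re J'(\omega_+(x))\ge2(\Im\omega_+(x))^2/\kappa\ge c'$. Thus $\omega$, $S$ and $g$ continue analytically from above to a disc of fixed radius about $x$, with uniform bounds. The points $S_\pm(x)$ are uniformly non-degenerate saddles of $\Phi(s)-sx$, with second derivatives $1/S_\pm'(x)$.

In \eqref{inner}, use the two arcs $S(x\pm iv)$, $0<v\le2\eta$, joined by the vertical segment from $S_-(x)$ to $S_+(x)$. On the arcs we have \eqref{path}. On the segment, $\Re(\Phi(s)-sx)$ increases with $|\Im s|$, because of the sign of $\Im X$. So only the two saddles contribute, and they give $\sqrt{\omega_+'}\,e^{Ng_+}$ and its conjugate.

In \eqref{asQ}, use $\cC_0$ and \eqref{cycle}. The upper saddle is crossed from right to left and contributes $-(2\pi i)^{-1}\sqrt{\omega_+'}\,e^{N(V-g_+)}$. The lower saddle contributes the conjugate.

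(b) By \eqref{Jprime}, $X'(s_0)=0$, and $X$ is bounded in a disc of fixed radius about $s_0$. With $s=s_0+u/(\beta N^{1/3})$,
\[
N\big(\Phi(s)-sz\big)=N\big(\Phi(s_0)-s_0z\big)+u^3/3-uy+\bigO(N^{-1/3}|u|^4).
\]
For $p$, use the arcs $S(x_0\pm iv)$. They leave $s_0$ in the directions $\arg u=\pm\pi/4$. For $Q$, use $\cC_0$, which passes vertically through $s_0$, and bend it in a small fixed disc to the directions $\arg u=\pm2\pi/3$. By \eqref{path} and \eqref{cycle}, the parts of the contours outside this disc are negligible. Inside it we obtain the Airy integrals. The contour for $p$ runs upwards, and that for $Q$ runs upwards if $\beta>0$ and downwards if $\beta<0$. This accounts for the factors $|\beta|$ and $\beta$. \qed

\subsection{Proof of Corollary \ref{cor:strong}}

Since $n/N\to0$, on $\Gamma$ we have $S=V'+o(1)$ and $W'(S(z))=z+o(1)$. By the maximum principle and \eqref{W}, $W$ converges near $[0,1]$ to the Legendre transform $V^*$ of $V$. In particular $x_k\to x_*$ and $NW''(a_k)/n^2\to\vartheta$. We have the exact identity
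\[
\Pi\Big(a_k+\frac un\Big)=\frac{\Pi'(a_k)}n\,\varphi_n(u)\exp\Big(\frac un\sum_{j\ne k}\frac1{a_k-a_j}\Big),\qquad
\varphi_n(u)=u\prod_{\substack{1-k\le l\le n-k\\ l\ne0}}\Big(1-\frac ul\Big)e^{u/l},
\]
and $\varphi_n\to\varphi$ locally uniformly.

In \eqref{inner}, take $\eta$ small, and integrate along the line $\Re s=a_k$ and two horizontal end pieces of length $\bigO(\eta^2)+o(1)$. Both $\Pi'(a_k)$ and $e^{N(W(a_k)-a_kz+V(z))}$ are of size $e^{o(N)}$. So the end pieces and the error term in \eqref{inner} are negligible. On the line, with $s=a_k+u/n$, the normalized integrand converges to $\varphi(u)e^{\vartheta u^2/2-uy}$. It is dominated by $Ce^{C|u|-c'|u|^2}$, because $|\varphi_n(iv)|\le\sinh(\pi|v|)/\pi$. This proves the first limit.

By \eqref{coef}, the term $j=k+l$ of $Q(z)/(\gamma_ke^{Na_kz})$ converges to $e^{ly-\vartheta l^2/2}/\varphi'(l)$. It is bounded by $Ce^{C|l|-c'l^2}/|\varphi_n'(l)|$. Now $\log|\varphi_n'(l)|$ is the difference between the convex function $\log\Gamma(k+l)+\log\Gamma(n-k-l+1)$ of $l$ and its tangent at $l=0$. So $|\varphi_n'(l)|\ge1$, and the second limit follows by dominated convergence. \qed

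\subsection{Proof of Theorem \ref{thm:sharp}}

For real $s$, let $Z(s)=\int e^{N(sx-V(x))}dx$, and let $\mathsf m(s)$ be the mean of the corresponding probability density. Then $F(s)=Z(s)(\mathsf m(s)-\mathsf m(0))$. The maximizers of $sx-V(x)$ satisfy $V'(x)=s$, so they move strictly to the right as $s$ increases. Hence $\mathsf m(s)-\mathsf m(0)$ stays away from zero for $s\ne0$, and
\[
N^{-1}\log\big(F(s)/s\big)\to V^*(s)=\max_x\big(sx-V(x)\big),\qquad s\in\R\setminus\{0\}.
\]
By hypothesis, the left-hand side is analytic in a fixed neighbourhood of any compact interval. Its real part is uniformly bounded above there. By Vitali's theorem, $V^*$ is real analytic.

The maximizer is therefore unique and equal to $x(s)=(V^*)'(s)$. Differentiating $V'(x(s))=s$ gives $V''(x(s))x'(s)=1$, with $x'(s)\ge0$. Since $x(s)$ is continuous and unbounded in both directions, $V''>0$ on all of $\R$. \qed

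\appendix

\section{Proof of Lemma \ref{lem:zeros}}

The space $\cE$ is a Chebyshev system on $\R$. By the usual sign change argument, $p$ has $n$ simple real zeros and $Q$ has $n-1$.

Let $q$ be a monic polynomial with distinct real zeros $y_1,\dots,y_{n-1}$. Up to a scalar factor, exactly one element of $\cE$ vanishes at these points. For distinct $a_j$ it is $\det(e^{Na_iy_k})_{i,k=1}^n$ with $y_n=x$. By the Harish-Chandra--Itzykson--Zuber formula, it is proportional to $q(x)H(x)$, where
\[
H(x)=\int_{\mathrm U(n)}\exp\big(N\Tr[A\,\mathsf U\operatorname{diag}(y_1,\dots,y_{n-1},x)\,\mathsf U^*]\big)\,d\mathsf U .
\]
This remains true for repeated $a_j$, by continuity. Clearly $H>0$ and $|H'|\le NKH$. In particular $Q=qH$ after normalizing $H$. The normalizing factor is positive, and $w$ is a probability density, because $\int qQe^{-NV}dx=1$.

Next let $f$ be any non-zero real polynomial of degree less than $n$, and let $w_f$ be the probability density proportional to $f^2He^{-NV}$. Expanding $f$ in Legendre polynomials gives $f(x)^2\le(4|x|)^{2n}\int_{-1}^1f^2$ for $|x|\ge1$. Therefore
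\[
w_f(x)\le(4|x|)^{2TN}\exp\Big(N\big(K(|x|+1)-V(x)+\max_{[-1,1]}V\big)\Big)\le e^{-cNx^2/4}
\]
for $|x|\ge R_1$, where $R_1$ depends only on $V,K,T$. Since $N\ge1/T$, the mean of $w_f$ is at most $R_0=R_1+4T/c$ in modulus.

It remains to note that every zero is such a mean. If $p(y)=0$, take $f=q=p/(x-y)$ with the corresponding $H$. Then \eqref{orthoII} with $Y=qH$ reads $\int(x-y)w_f(x)\,dx=0$. If $Q=qH$ and $q(y)=0$, take $f=q/(x-y)$. Then \eqref{orthoI} gives the same identity. \qed

\end{document}
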